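\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\title{Tree decompositions of dense regular expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Graham and H\"aggkvist conjectured that every $2m$-regular graph decomposes into copies of any given tree with $m$ edges. For complete graphs this is Ringel's conjecture, proved for large $m$ by Montgomery, Pokrovskiy and Sudakov and by Keevash and Staden; the second proof also covers dense quasirandom graphs. We prove the Graham--H\"aggkvist conjecture for all large dense graphs whose two-sided spectral gap is an arbitrarily small constant fraction of the degree. The decomposition is exact, the tree is arbitrary, and the proof also applies to almost regular graphs.

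In particular, for every $\eps>0$ and all large $m$, the conjecture holds for every $2m$-regular graph on at most $(4-\eps)m$ vertices.
\end{abstract}

\maketitle

\section{Introduction}

A graph $G$ \emph{decomposes} into copies of $H$ if its edges can be partitioned into subgraphs isomorphic to $H$. Some of the oldest questions on decompositions into large graphs concern trees. In 1963 Ringel~\cite{Rin} conjectured that $K_{2m+1}$ decomposes into copies of any tree with $m$ edges. Graham and H\"aggkvist (see~\cite{Hag}) proposed that only the degree of the host graph should matter.

\begin{conjecture}\label{conj}
Every $2m$-regular graph decomposes into copies of any tree with $m$ edges.
\end{conjecture}

Much of the progress on large trees assumes a bound on their degrees. After an approximate result of B\"ottcher, Hladk\'y, Piguet and Taraz~\cite{BHPT}, Joos, Kim, K\"uhn and Osthus~\cite{JKKO} found exact decompositions of dense quasirandom graphs into bounded degree trees. Allen, B\"ottcher, Clemens, Hladk\'y, Piguet and Taraz~\cite{ABCHPT} raised the degree bound to $cn/\log n$, where $n$ is the order of the host.

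Less is known when the host is not quasirandom. Condon, Kim, K\"uhn and Osthus~\cite{CKKO} showed that almost regular graphs of degree at least $(\frac12+o(1))n$ have approximate decompositions into bounded degree trees. Kim, Kim and Liu~\cite{KKL} allowed any linear degree for hosts without large bipartite holes, and deduced an approximate Ringel-type theorem for such hosts and bounded degree trees. Conjecture~\ref{conj} itself is known when the girth of the host exceeds the diameter of the tree (see~\cite{Hag,Sne}), and Montgomery, M\"uyesser, Pokrovskiy and Sudakov~\cite{MMPS} proved it approximately for paths.

For arbitrary trees, Ringel's conjecture was proved for large $m$ by Montgomery, Pokrovskiy and Sudakov~\cite{MPS} and by Keevash and Staden~\cite{KS}. The first proof relies on the cyclic symmetry of $K_{2m+1}$. The second works in dense graphs in which all small vertex sets have about as many common neighbours as in a random graph. Our main theorem replaces quasirandomness by a weak expansion condition.

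\begin{theorem}\label{thm:main}
For all $\alpha,\beta>0$ and every integer $\ell\ge2$, there exist $\xi>0$ and $n_0$ such that the following holds for $n\ge n_0$ and $m\ge\alpha n$. Let $G$ be an $n$-vertex graph with $mn$ edges such that
\begin{enumerate}[label=\rm(\roman*)]
\item $d_G(v)=2m\pm\xi n$ for every vertex $v$;
\item any two vertices, not necessarily distinct, are joined by at least $\beta n^{\ell-1}$ walks of length $\ell$.
\end{enumerate}
Then $G$ decomposes into $n$ copies of any tree with $m$ edges.
\end{theorem}

The case $\ell=2$ already contains the theorem of Keevash and Staden, and hence Ringel's conjecture for large $m$; we use neither result. It also gives a Dirac-type statement, since two vertices of a $2m$-regular graph have at least $4m-n$ common neighbours.

\begin{corollary}\label{cor:dirac}
For every $\eps>0$ and all sufficiently large $m$, every $2m$-regular graph on at most $(4-\eps)m$ vertices decomposes into copies of any tree with $m$ edges.
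\end{corollary}

Suppose next that $G$ is $2m$-regular and all eigenvalues but the largest have absolute value at most $(1-\beta)2m$. Then any two vertices are joined by at least $(2m)^\ell/n-(1-\beta)^{\ell-2}(2m)^{\ell-1}$ walks of length $\ell$. Taking $\ell$ large gives the following.

\begin{corollary}
For all $\alpha,\beta>0$ and all sufficiently large $n$, Conjecture~\ref{conj} holds for every $n$-vertex $2m$-regular graph with $m\ge\alpha n$ whose nontrivial eigenvalues have absolute value at most $(1-\beta)2m$.
\end{corollary}

The size of the tree cannot be increased, as $K_{2m+1}$ has no decomposition into stars with more than $m$ edges. Condition (ii) cannot be dropped from Theorem~\ref{thm:main}: take two disjoint almost regular graphs on $n/2$ vertices whose numbers of edges are not divisible by $m$. This example also shows that the constant $4$ in Corollary~\ref{cor:dirac} is optimal for almost regular graphs.

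We do not settle Conjecture~\ref{conj} in full. Our theorem does not cover sparse graphs, or dense graphs that have a sparse cut or are nearly bipartite. In particular, it does not cover all the hosts considered in~\cite{KKL}.

\begin{question}
Can condition {\rm(ii)} be replaced by the assumption that there is an edge between any two disjoint sets of $\xi n$ vertices?
\end{question}

We first embed a small core of the tree $n$ times, so that each core vertex visits every host vertex once. This is the classical device behind the large girth case. The rest of the tree falls into bounded pieces, which we distribute by random walks, as in~\cite{KMO}. The walks do not load the edges evenly. A convexity argument lets leaves or bare paths remove this error exactly, so the uncovered graph can be made far smaller than the absorbing structure that caused the error.

As in~\cite{MPS,KS}, the last stage depends on whether the tree has large stars, scattered leaves or long bare paths. The use of an orientation to embed the last leaves comes from~\cite{JKKO,ABCT}, and completing a nibble from a random reserve is as in~\cite{DP}. For bare paths we build an absorber modelled on a Clos switching network~\cite{Clos}.

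\section{Preliminaries}

Constants in a hierarchy $a\ll b$ are chosen from right to left, and inessential roundings are omitted. We use the standard inequalities of Chernoff, Azuma and McDiarmid (see~\cite{McD}), with union bounds over polynomially many events. We also use the following form of Chernoff's inequality: if adapted variables $X_i\in[0,b]$ have conditional expectations that always sum to at most $M$, then $\mathbb P(\sum X_i\ge2M+t)\le e^{-t/b}$. The neighbour of a leaf $z$ is its \emph{parent} $z^-$.

For a graph $F$, let $h(F)$ be the minimum of $e_F(U,V(F)\setminus U)/|U|$ over $0<|U|\le|F|/2$. Deleting a subgraph of maximum degree $\Delta$ lowers $h(F)$ by at most $\Delta$.

\begin{lemma}\label{lem:h}
Let $F$ be a graph on $N$ vertices, and let $h=h(F)$.
\begin{enumerate}[label=\rm(\roman*)]
\item If $q:V(F)\to[-th,th]$ sums to zero, there is a flow with net outflow $q(v)$ at each $v$ and value at most $t$ on each edge.
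\item If integers $b(v)=d_F(v)/2\pm h/2$ sum to $e(F)$, then $F$ has an orientation with out-degrees $b(v)$.
\item If any two distinct vertices are joined, for some $j\le j_0$, by at least $cN^{j-1}$ walks of length $j$, then $h\ge cN/(4j_0^2)$.
\item If edges are kept independently with probability $p$ and $ph\ge\log^2N$, then with high probability the resulting graph $F'$ has $h(F')\ge ph/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is the max-flow min-cut theorem. In (ii), each set $U$ spans at most $\sum_{v\in U}b(v)$ edges, so Hakimi's theorem~\cite{Hak} applies. For (iii), count the walks between the two sides of a cut; each edge lies on at most $2jN^{j-1}$ walks of length $j$. For (iv), apply Chernoff's inequality to each cut.
\end{proof}

\begin{lemma}\label{lem:match}
Suppose $1/s\ll\gamma\ll\alpha,\beta$. Let $B$ be a bipartite graph with parts of size $s$, with $h(B)\ge\beta s$ and all degrees $d\pm\gamma s$, where $\alpha s\le d\le s$. Then $B$ has a random perfect matching containing each edge with probability at most $2/d$, and $B$ has a Hamilton cycle.
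\end{lemma}

\begin{proof}
Give each edge weight $1/d$. By Lemma~\ref{lem:h}(i), changing each weight by at most $1/d$ yields a fractional perfect matching. Birkhoff's theorem gives the first claim.

Direct all edges from one part to the other and contract a perfect matching. It suffices to find a directed Hamilton cycle. Choose $\gamma\ll\nu\ll\tau\ll\alpha,\beta$. K\"uhn, Osthus and Treglown~\cite{KOT} proved that a digraph on $s$ vertices with minimum semidegree at least $\alpha s/2$ is Hamiltonian if, for every $S$ with $\tau s\le|S|\le(1-\tau)s$, the set $S'$ of vertices with at least $\nu s$ in-neighbours in $S$ has size at least $|S|+\nu s$.

Suppose $S$ fails this, and view $S,S'$ in opposite parts of $B$. At most $2\nu s^2$ edges leave $S\cup S'$ from $S$. Comparing degree sums, at most $4\nu s^2$ leave it from $S'$. Both $S\cup S'$ and its complement have at least $\tau s$ vertices, contradicting $h(B)\ge\beta s$.
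\end{proof}

We need two further known results.

\begin{theorem}[Haxell~\cite{Hax}]\label{thm:hax}
If a graph of maximum degree at most $\Delta\ge1$ is partitioned into parts of size at least $2\Delta$, then some independent set meets every part.
\end{theorem}

\begin{theorem}[Ehard, Glock and Joos~\cite{EGJ}]\label{thm:egj}
Let $0<\delta<1$, $k\ge2$ and $\eps=\delta/(50k^2)$, and let $\Delta$ be sufficiently large. Let $\mathcal H$ be a $k$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1-\delta}$ and at most $\exp(\Delta^{\eps^2})$ edges. Given at most $\exp(\Delta^{\eps^2})$ functions $\omega:E(\mathcal H)\to\mathbb R_{\ge0}$, there is a matching $M$ such that $\omega(M)=(1\pm\Delta^{-\eps})\omega(E(\mathcal H))/\Delta$ for each given $\omega$ with $\omega(E(\mathcal H))\ge\Delta^{1+\delta}\max\omega$.
\end{theorem}

In a hypergraph with nonnegative edge weights $w$, write $w(u)$ and $w(u,v)$ for the total weight of the hyperedges containing $u$, and both $u$ and $v$, respectively. An \emph{$(n,k,\sigma)$-system} is such a hypergraph on at most $n^3$ vertices, divided into \emph{tasks} and \emph{resources}, with the following properties. Each hyperedge consists of one task and between $1$ and $k$ resources. We have $w(a)=1\pm n^{-\sigma}$ for tasks, $w(u)\le1$ for resources, and $w(u,v)\le n^{-\sigma}$ for all distinct vertices.

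\begin{lemma}\label{lem:thin}
Suppose $1/n\ll p,\sigma,1/k$. In an $(n,k,\sigma)$-system, let each resource $u$ be \emph{alive} with probability $p_u\ge p$, as determined by one member of a family of independent random variables. Suppose each variable governs at most five resources, no two in a common hyperedge. Put $w'(e)=w(e)/\prod_{u\in e}p_u$ if all resources $u$ of $e$ are alive, and $w'(e)=0$ otherwise. Then with high probability $w'(a)=1\pm n^{-\sigma/3}$ for every task $a$, and $w'(u)=w(u)/p_u\pm n^{-\sigma/3}$ for every alive resource $u$.
\end{lemma}

\begin{proof}
For a resource, condition on its own variable. The expectations are then $w(a)$ and $w(u)/p_u$. Each remaining variable has effect at most $5p^{-k}n^{-\sigma}$, and these effects sum to at most $2kp^{-k}$. Apply McDiarmid's inequality.
\end{proof}

\begin{lemma}\label{lem:round}
Suppose $1/n\ll\eta,\sigma,1/k$. Consider an $(n,k,\sigma)$-system with $w(u)\le1-\eta$ for all resources, and at most $n^3$ functions $g$ from the resources to $[0,1]$. There is a matching that covers every task and, for each $g$, leaves uncovered resources of total $g$-value at most $\sum_u g(u)(1-w(u)+\eta)+n^\sigma$.
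\end{lemma}

\begin{proof}
Reserve each resource independently with probability $p=\eta/3$. Lemma~\ref{lem:thin}, applied to the unreserved and to the reserved resources, gives weights $w_1$ and $w_2$. Let $\Delta=n^{3k+5}$. Form $\mathcal H_i$ by taking $\lfloor\Delta w_i(e)/(1+n^{-\sigma/4})\rfloor$ copies of each hyperedge $e$, and pad each copy with new vertices to size $k+2$. Tasks have degree $(1-o(1))\Delta$ in both hypergraphs. In $\mathcal H_1$, degrees are at most $\Delta$ and codegrees are $O(\Delta n^{-\sigma})$.

Apply Theorem~\ref{thm:egj} to $\mathcal H_1$ with $\Delta^\delta=n^{\sigma/2}$. For each function $\omega$ that we specify, the matching satisfies
\[
\omega(M)\ge(1-o(1))\omega(E(\mathcal H_1))/\Delta-n^{\sigma/2}\max\omega .
\]
For each $g$ we specify $\omega(e)=\sum_{u\in e}g(u)$. This gives the required bound: it is trivial if $\sum g\le n^\sigma$, and otherwise Chernoff's inequality lets us assume that the unreserved resources carry a $(1-p)$-share of $\sum g(u)w(u)$, up to an error $o(\sum g)$.

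For each reserved $u$ we also specify $\omega(e)=w_2(a,u)$, where $a$ is the task in $e$. Here $\max\omega=O(n^{-\sigma})$ and $w_2(u)=O(1)$, so the tasks missed by $M$ contribute $o(1)$ to $w_2(u)$. Each missed task therefore has at least $\Delta/2$ hyperedges in $\mathcal H_2$, and each of these meets $o(\Delta)$ hyperedges of other missed tasks. Theorem~\ref{thm:hax} completes the matching.
\end{proof}

From now on, $G$ is as in Theorem~\ref{thm:main}, $V=V(G)$, and $T$ is a tree with $m$ edges. Since $\delta(G)\ge\alpha n$, any two vertices are joined by at least $\beta\alpha^{j-\ell}n^{j-1}$ walks of each length $j\ge\ell$. We may thus assume that $\ell$ is even. Fix $1/n\ll\xi\ll\lambda\ll\alpha,\beta,1/\ell$.

Given an orientation of $G$ and sets $X,Y\subseteq V$, let $B(X,Y)$ be the bipartite graph on disjoint copies of $X$ and $Y$ whose edges are the arcs from $X$ to $Y$.

\begin{lemma}\label{lem:label}
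We can orient $G$ and identify $V$ with $\Z_n$ so that the following holds whenever $X$ and $Y$ are each a union of at most three intervals and $|X|=|Y|=s\ge\sqrt n/4$.
\begin{enumerate}[label=\rm(\roman*)]
\item Each vertex has $(m/n\pm2\xi)s$ out-neighbours in $X$, and the same estimate holds for in-neighbours.
\item For $\ell\le j\le4\ell+2$, any two distinct vertices are joined in the undirected graph $G$ by at least $\lambda s^{j-1}$ paths of length $j$ with all inner vertices in $X$.
\item $h(G[X])\ge\lambda s$ and $h(B(X,Y))\ge\lambda s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the orientation and labelling uniformly at random. Part (i) follows from Chernoff's inequality. All but $O(n^{j-2})$ walks of length $j$ between given ends have no other repetition of vertices. Given the labels of its ends, such a walk has its inner vertices in prescribed sets among $X,Y$ with probability $(1-o(1))(s/n)^{j-1}$. If its edges are distinct, they have prescribed directions with probability $2^{-j}$. Expose the vertices with labels in $X\cup Y$, and then the orientation. Azuma's inequality gives (ii), and gives $\Omega(s^{j-1})$ walks of length $j\in\{\ell,\ell+1\}$ between any two distinct vertices of $B(X,Y)$. Now use Lemma~\ref{lem:h}(iii).
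\end{proof}

Fix this labelling and orientation. Partition $\Z_n$ into intervals, called \emph{segments}, whose lengths lie in $[\sqrt n,2\sqrt n]$ and are divisible by $3$ or $4$. Split each segment into three or four equal intervals, called \emph{blocks}. We index the $n$ copies of $T$ by $P\in\Z_n$, so copies also belong to segments and blocks.

A vertex of $T$ is \emph{big} if its degree is at least $n^{0.9}$. As $2m<n$, there are at most $n^{0.1}$ big vertices. Let $T'$ be an induced subforest of $T$, and let $C\subseteq V(T')$ contain all big vertices. The components of $T'-C$ are \emph{pieces}, and the neighbours of a piece in $C$ are its \emph{anchors}. We call $C$ a \emph{$(K,\eps)$-core} of $T'$ if the following hold.
\begin{enumerate}[label=\rm(P\arabic*)]
\item Each piece has at most $K$ vertices and one or two anchors.
\item If a piece has two anchors, they are at distance at least $1/\eps$ and neither is big.
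\item The number $k_t$ of pieces anchored at a big vertex $t$ is $0$ or at least $n^{0.8}$, and $\sum_tk_t$ is $0$ or at least $n/K$.
\end{enumerate}

\begin{lemma}\label{lem:core}
Suppose $1/n\ll1/K,\eps\ll1$. Let $C_0\subseteq V(T')$ contain all big vertices, meet every component of $T'$ and have size at most $n/K$. Then $C_0$ lies in a $(K,\eps)$-core of size at most $5n/(\eps K)$.
\end{lemma}

\begin{proof}
Add at most $n/K$ vertices so that all pieces have at most $K$ vertices. Add the branch vertices of the smallest subforest connecting the chosen vertices within each component. We now have at most $4n/K$ vertices, (P1) holds, and at most $4n/K$ pieces have two anchors. For each such piece, consider the path between its anchors. Add the whole path if its length is less than $1/\eps+2$, and its first and last inner vertices otherwise. This gives (P2). For (P3), add the first vertex of each piece at a big vertex $t$ with $k_t<n^{0.8}$. If fewer than $n/K$ pieces at big vertices then remain, add their first vertices too.
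\end{proof}

The next lemma embeds all $n$ copies of the core.

\begin{lemma}\label{lem:bij}
Suppose $\xi\ll\gamma\ll\mu\ll\lambda$. Let $C\subseteq V(T)$ contain all big vertices, with $|C|\le\gamma n$, and fix a big vertex $t_0$ if there is one. Let $f_1,f_2:C\to[0,n^{0.9}]$, and let $\Lambda\subseteq C$ be a set of leaves of $T$ whose parents are in $C$ and are not big. There are edge-disjoint embeddings $\phi_P$ of $T[C]$ in $G$, for $P\in\Z_n$, with the following properties, where $C_P=\phi_P(C)$.
\begin{enumerate}[label=\rm(C\arabic*)]
\item For all $t\in C$ and $x\in V$, exactly one copy $P=P(x,t)$ has $\phi_P(t)=x$.
\item If $P$ is in the segment $J$, then $\phi_P(t)\in J$ for big $t$, and $\phi_P(t)\in J+[2\sqrt n,\mu n]$ for all other $t\in C$. No distinct $x,y$ in one segment satisfy both $y\in C_{P(x,t_0)}$ and $x\in C_{P(y,t_0)}$.
\item For $x\ne y$ and $i\in\{1,2\}$, we have $\sum_{t:\,y\in C_{P(x,t)}}f_i(t)\le\sqrt\gamma\sum_tf_i(t)+n^{0.95}$.
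\item For all $P$ and $x$, at most $\sqrt\gamma|\Lambda|+n^{0.95}$ leaves $z\in\Lambda$ have $\phi_{P(x,z^-)}(z)\in C_P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Order $C$ so that each $t$ has at most one earlier neighbour $t^-$, and leaves of $\Lambda$ follow their parents. Put $j_t=0$ for big $t$. For every other $t$, choose $j_t\in[2\sqrt n,\mu n]$ independently and uniformly. Let $\gamma'=50\gamma/\mu$. By Chernoff's inequality we may assume that
\begin{equation}\label{eq:window}
\text{each interval of length $20\sqrt n$ contains $j_t$, or $j_t-j_{t^-}$, for at most $2\gamma'\sqrt n$ vertices $t$.}
\end{equation}
For a block $I$, define its target $I_t$ to be $I+j_t$ if $t$ is not big, and $I$ if $t=t_0$. For other big $t$, let $I_t$ be the cyclically next block in the same segment. For each $t$, the targets partition $V$. We map the copies in $I$ bijectively to $I_t$. This ensures (C1) and (C2), and $\phi_P(t)$ is within $2\sqrt n$ of $P+j_t$.

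Embed the vertices $t$ in order. For each block $I$, take $B(I_{t^-},I_t)$ and identify its first part with the copies in $I$. If $t^-$ does not exist, take the complete bipartite graph instead. Delete the arcs already used and the pairs $(P,y)$ for which $y$ is already in copy $P$. By \eqref{eq:window}, each vertex loses at most $4\gamma'\sqrt n$ edges. Lemmas~\ref{lem:label} and~\ref{lem:match} give a random perfect matching in which each pair has probability at most $p=8/(\alpha\sqrt n)$. Use it to embed $t$. All embedded edges are distinct arcs, so the embeddings are edge-disjoint.

The sum in (C3) can grow in two ways. First, $t$ may be sent to $x$ in a copy already containing $y$. At most $2\gamma'\sqrt n$ copies in a block contain $y$, so this has conditional probability at most $2p\gamma'\sqrt n$. Second, a later vertex $t'$ may be sent to $y$ in $P(x,t)$. For each $t$, this is possible in at most $2\gamma'\sqrt n$ steps, each with probability at most $p$. The conditional expectations of the increments thus sum to at most $32\gamma'\sum f_i/\alpha$. Each increment is at most $2n^{0.9}$, so (C3) holds with high probability.

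For (C4), at most $n^{0.9}$ leaves $z$ have $P(x,z^-)=P$. For the others, the vertices $\phi_{P(x,z^-)}(z)$ are distinct. Such a vertex lands in the existing part of $C_P$ with conditional probability at most $2p\gamma'\sqrt n$. Afterwards, copy $P$ can hit it in at most $2\gamma'\sqrt n$ steps. The same inequality applies, now with increments at most $2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We deduce the theorem from the following lemma, whose proof is given in Section~\ref{sec:bulk}. It embeds all the pieces. Its important feature is that $\eta$, which measures the uncovered part of $H$, may be far smaller than the perturbation $\eps$.

\begin{lemma}\label{lem:bulk}
Suppose $1/n\ll\eta,1/K$ and $\eta,\xi\le\eps\ll\delta\ll\lambda$. Let $C$ be a $(K,\eps)$-core of an induced subforest $T'$ of $T$, and let the embeddings $\phi_P$ of $T[C]$ satisfy {\rm(C1)} and {\rm(C2)}. Let $H$ be a spanning subgraph of $G$ avoiding their edges, and let $C_P\subseteq F_P\subseteq V$. Assume the following.
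\begin{enumerate}[label=\rm(A\arabic*)]
\item $\Delta(G-H)\le\eps n$, each $|F_P|\le\eps n$, and each vertex is in at most $\eps n$ sets $F_P$.
\item $(e(T')-e(T[C]))\,n=(1-\eta)e(H)$.
\item One of the following holds.
\begin{enumerate}[label=\rm(\alph*)]
\item There is a collection of pieces, each with two anchors and with all vertices of degree two in $T$, that are incident with $\delta m$ edges in total.
\item There are $\delta m$ leaves of $T$ in $V(T')\setminus C$ whose parents are not big. For all $x\ne y$, at most $\eps n$ of them have a parent $t\in C$ with $y\in F_{P(x,t)}$.
\end{enumerate}
\end{enumerate}
Given at most $n^3$ functions $g:E(H)\to[0,1]$, the maps $\phi_P$ extend to edge-disjoint embeddings of $T'$, with all new edges in $H$ and all new vertices of copy $P$ outside $F_P$. Moreover, the set $L'$ of unused edges of $H$ satisfies $g(L')\le2\eta g(E(H))+n^{0.02}$ for each $g$.
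\end{lemma}

Choose $\xi\ll\delta_2\ll\delta_1\ll\mu\ll\lambda$. Let $T^*$ be obtained from $T$ by deleting all leaves with a big parent. We distinguish three cases.

\step{Case 1. $|T^*|\le\delta_1m$.}
Let $Q$ be the set of big vertices adjacent to at least $n^{0.8}$ leaves. Let $k_t$ be the number of leaves at $t\in Q$, and put $r=\sum_{t\in Q}k_t$. Let $C$ consist of all vertices other than these $r$ leaves. Then $|C|\le\delta_1n$. Apply Lemma~\ref{lem:bij} with some $t_0\in Q$. The graph $G'$ of unused edges has $rn$ edges and degrees $2r\pm\xi n$.

We orient $G'$ afresh. First consider edges whose ends are at distance at most $2\mu n$ in $\Z_n$. If both ends lie in one segment, choose a direction $x\to y$ with $y\notin C_{P(x,t_0)}$, using (C2). Otherwise, choose $x\to y$ with $x-y\in(0,2\mu n]$. Declare each remaining edge flexible with probability $1/2$, and otherwise orient it uniformly at random. With high probability the flexible graph has $h\ge\lambda n/5$. Also, at each vertex, the out-degree so far plus half the flexible degree is $r\pm8\mu n$. Lemma~\ref{lem:h}(ii) completes an orientation with all out-degrees $r$. Thanks to the randomly oriented edges, we may assume that for distinct $x,x'$ in one segment,
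\begin{equation}\label{eq:private}
\text{at least $m/10$ vertices of $N^+(x)\setminus N^+(x')$ are at distance more than $3\mu n$ from $x$.}
\end{equation}

For each segment $J$ and $y\notin J$, independently choose $\tau(y,J)\in Q$, equal to $t$ with probability $k_t/r$. For $y\in J$, put $\tau(y,J)=t_0$. Give an arc $x\to y$ with $x\in J$ to the copy $P(x,t)$ as a leaf edge at $t=\tau(y,J)$. By (C2) and our orientation, $y$ is not in the core of this copy. A copy $P\in J$ can receive $y$ only from $\phi_P(\tau(y,J))$, so its leaves are distinct.

With high probability, each $t\in Q$ receives $k_t\pm n^{0.6}$ leaves in each copy. Moreover, for all distinct $x,x'\in J$ and $t\in Q$, at least $n^{0.8}/20$ of the vertices $y$ in \eqref{eq:private} have $\tau(y,J)=t$.

The total number of leaves at each host vertex $x$ is correct. Suppose that $P(x,t)$ has too many at $x$ and $P'=P(x,t')$ has too few. Put $x'=\phi_{P'}(t)$, so $x'\neq x$. Choose $y$ as in \eqref{eq:private} with $\tau(y,J)=t$, such that $xy$ has not been moved and $y$ has not been added to $P'$. Then $y$ is neither a core vertex nor an original leaf of $P'$, so we can move $xy$ to $P'$. At most $n^{0.7}$ moves occur at one host vertex, and at most $n^{0.7}$ add to one copy. Thus a suitable $y$ always exists, and the moves end with a decomposition.

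\step{Case 2. At least $\delta_2m$ leaves have a parent that is not big.}
Choose
\[
\xi\ll\eta\ll\rho\ll1/K\ll\zeta\ll\eps\ll\delta_2,\qquad r=\rho n,\qquad\gamma=5/(\eps K).
\]
Among these leaves take disjoint sets $\Lambda_0$ and $\Lambda_1$ of sizes $r$ and $n/(4K)$. Let $T'=T-\Lambda_0$. By Lemma~\ref{lem:core}, $T'$ has a core $C$ of size at most $\gamma n$ containing $\Lambda_1$ and the parents of $\Lambda_0\cup\Lambda_1$. Take a set $\Lambda_2$ of $\delta_2m/2$ further such leaves outside $C$. For $t\in C$, let $f_i(t)$ count its neighbours in $\Lambda_i$. Apply Lemma~\ref{lem:bij} with $\Lambda=\Lambda_1$.

For each $P$, form $Z_P\subseteq V\setminus C_P$ by taking vertices independently with probability $\zeta$. An \emph{exchange} for $(x,y,P)$, where $x\neq y$, is a leaf $z\in\Lambda_1$ such that
\[
y\in Z_{P'}\quad\text{and}\quad y'\in Z_P,\qquad\text{where }P'=P(x,z^-)\text{ and }y'=\phi_{P'}(z).
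\]
By (C3) and (C4), at least half the leaves in $\Lambda_1$ have $y\notin C_{P'}$ and $y'\notin C_P$. Each copy $P'$ accounts for at most $n^{0.9}$ of them, and their vertices $y'$ are distinct. Applying Chernoff's inequality to the sets $Z_{P'}$ and then to $Z_P$, we may assume that every triple has at least $\zeta^2|\Lambda_1|/4$ exchanges. Similarly, by (C3), we may assume that $\Lambda_2$ and the sets $F_P=C_P\cup Z_P$ satisfy (A3)(b) and the conditions on $F_P$ in (A1).

Form a graph $R$ by taking unused edges independently with a common probability, so that $\mathbb E\,e(R)=rn-\eta n^2$. With high probability $R$ has degrees $(1\pm\lambda/100)2r$, $h(R)\ge\lambda r/4$, and
\begin{equation}\label{eq:spread}
\sum_{t:\,\phi_P(t)y\in E(R)}f_1(t)\le r\qquad\text{for all $P$ and $y$.}
\end{equation}
Let $H$ consist of the other unused edges. Then (A2) holds with a parameter between $\eta$ and $2\eta/\alpha$. Apply Lemma~\ref{lem:bulk}. For $g$, use the indicator of the edges at each vertex, and for each $(P,y)$ the function with value $f_1(t)/n^{0.9}$ on $\phi_P(t)y$ and zero elsewhere. The leftover $L'$ has maximum degree at most $\sqrt\eta\,n$ and satisfies \eqref{eq:spread} in place of $R$.

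The graph $R\cup L'$ has $rn$ edges. By Lemma~\ref{lem:h}(ii), orient it with all out-degrees $r$. Exactly $r$ missing leaves have their parent at any given $x$. Pair them arbitrarily with the arcs leaving $x$. An arc $x\to y$ paired with a leaf of copy $P$ gives a \emph{request} $(x,y,P)$. An exchange meets this request: copy $P'$ uses $xy$ instead of $xy'$, and copy $P$ uses $xy'$ for its missing leaf.

Exchanges for different requests \emph{conflict} if they move the same leaf of the same copy, or if they share one of their new pairs $(P',y)$ and $(P,y')$. An embedded leaf is moved by at most $r$ exchanges. A given pair occurs as $(P',y)$ at most $2r$ times, by \eqref{eq:spread} for $R$ and $L'$. It occurs as $(P,y')$ at most $r$ times, once for each missing leaf of $P$. So each exchange has at most $7r$ conflicts. Since $\zeta^2|\Lambda_1|/4\ge14r$, Theorem~\ref{thm:hax} selects an exchange for every request without conflicts. Each copy $P$ gains distinct vertices of $Z_P$, so performing these exchanges gives a decomposition.

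\step{Case 3. Neither of the previous cases holds.}
Choose
\[
\delta_2\ll\eta\ll\rho\ll1/K\ll1/k\ll\kappa\ll\eps\ll\delta_1,\qquad r=\rho n,\qquad\gamma=5/(\eps K).
\]

\step{Step 1. Preparing the tree.}
The tree $T^*$ has more than $\delta_1m$ vertices and at most $2\delta_2m$ leaves. Delete its leaves, branch vertices and big vertices. At most $5\delta_2m$ vertices are deleted, and what remains is a union of at most $5\delta_2m$ paths whose vertices have degree two in $T$.

Fix a leaf $z$ of $T$. Inside these paths choose disjoint subpaths avoiding $z^-$: $\lfloor\delta_1m/(3K)\rfloor$ of length $K$, called \emph{long paths}, and $k^2r$ of length $4\ell+2$, called \emph{slots}. Obtain $T'$ by deleting $z$ and the interiors of the slots. Apply Lemma~\ref{lem:core} to $T'$ minus the interiors of the long paths, with $C_0$ consisting of $z^-$, the big vertices and the ends of all chosen paths. We obtain a core $C$ of $T'$ with $|C|\le\gamma n$ for which the interiors of the long paths are pieces. Embed it by Lemma~\ref{lem:bij}.

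Join a copy $P$ to a vertex $y\notin C_P$ if $\phi_P(z^-)\to y$ is an unused arc. This bipartite graph is $B(V,V)$ minus a subgraph of maximum degree at most $2\gamma n$. By Lemma~\ref{lem:match}, it has a Hamilton cycle. Assign to each copy its two neighbours on the cycle as \emph{offers} for the image of $z$, and set aside the $2n$ corresponding edges.

\step{Step 2. Building the absorber.}
Partition $V$ into intervals $X_0,\dots,X_k$ whose sizes differ by at most one. A \emph{district} is a set $S=X_0\cup X_i\cup X_j$ with $1\le i<j\le k$, so $2n/k\le|S|\le3n/k$. We set aside edge-disjoint graphs $R_S\subseteq G[S]$. Independently for each available edge, put it in $R_S$ with probability $p_S$ for each district $S$ containing it, where $\mathbb E\,e(R_S)=2r|S|-\eta n^2$. By Lemmas~\ref{lem:label} and~\ref{lem:h}(iv) and concentration, we may assume the following.
\begin{enumerate}[label=\rm(R\arabic*)]
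\item $R_S$ has $2r|S|-(1\pm o(1))\eta n^2$ edges, degrees $(4\pm\lambda/10)r$ and $h(R_S)\ge\lambda r/2$. Also $\delta(R_S[X_0])\ge r$.
\item For $S\ne S'$, any two distinct vertices of $S\cap S'$ are joined by at least $\rho^{\ell+1}n^{\ell-1}$ paths of length $\ell$ that have their inner vertices in $X_0$ and alternate between $R_S$ and $R_{S'}$.
\end{enumerate}

Fix an interval $Y$ of length $\kappa n$, and call $\kappa n$ of the copies \emph{absorbing}. For each absorbing copy $P$, let $Z_P$ be the union of $Y$, $X_0$ and $\kappa k$ random sets among $X_1,\dots,X_k$. For other copies put $Z_P=\emptyset$. We may assume that each district lies in at least $\kappa^3n/2$ sets $Z_P$.

For each district $S$ create $r$ \emph{groups}. Give each group two \emph{terminals} $a,a'\notin S$, with all terminals distinct. Its members are $|S|$ copies, chosen uniformly among those with $S\subseteq Z_P$ whose core and offers avoid $a$ and $a'$. There are at least $\kappa^3n/3$ candidates, so we may assume that any two groups share at most $n/(10k)$ copies. Each copy assigns a different slot to each group containing it.

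We now find the following edge-disjoint paths in the available part of $G$. All their inner vertices will be non-terminal vertices of $Y$.
\begin{itemize}
\item For each slot assigned to a group, two paths of length $\ell$ join the images of its ends to $a$ and $a'$, respectively. Each unassigned slot is embedded completely. These paths extend their copy injectively and avoid its offers.
\item For each group and each $v$ in its district $S$, two \emph{spokes} of length $\ell$ join $v$ to $a$ and to $a'$. The spokes of one group are internally disjoint, with inner vertices outside $S$. They do not yet belong to any copy.
\end{itemize}
Choose these at most $3k^2\rho n^2$ paths greedily, never using as an inner vertex one that is already inner to $\sqrt\rho\,n$ paths. At each stage at most $10\ell n/k$ vertices are forbidden, and each vertex meets at most $7n/k$ unavailable edges. Since $1/k\ll\kappa$, Lemma~\ref{lem:label}(ii) supplies the next path.

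\step{Step 3. Embedding the pieces and distributing the leftover.}
Let $F_P$ consist of $Z_P$ and all vertices assigned to $P$ so far, including offers and terminals. Let $H$ consist of the edges not yet used or set aside. Each assigned slot still lacks $2\ell+2$ edges, of which the spokes account for $2\ell$. Hence $e(H)$ exceeds the number of edges needed for the pieces by
\[
\sum_S\big(2r|S|-e(R_S)\big)-n .
\]
Thus (A2) holds with a parameter between $\eta$ and $k^2\eta/\alpha$. Conditions (A1) and (A3)(a) also hold. Lemma~\ref{lem:bulk} embeds all the pieces and leaves a graph $L'$ with $\Delta(L')\le3k^2\eta n/\alpha$.

Embed $z$ at one of its two offers in each copy. Let $L$ consist of $L'$, all the $R_S$ and the $n$ rejected edges. Then $e(L)=\sum_S2r|S|$. Changing one choice changes the parity of the $L$-degree at exactly its two offers. The pairs of offers form a cycle through $V$, so we can make all degrees of $L$ even.

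We next partition $L$ into graphs $L_S\subseteq G[S]$, each with $2r|S|$ edges and all degrees even. Start with $L_S=R_S$, and put each remaining edge in any district containing it. Correct the sizes by moving randomly chosen edges of $R_S[X_0]$ from districts with too many edges to those with too few. By (R1), we may assume that the edges added or moved so far form a graph of maximum degree at most $\sqrt\eta\,n$.

Exchanging the two districts along a path from (R2) preserves their sizes. In both districts it changes the degree parity at exactly the two ends. A vertex $v\notin X_0$ has odd degree in an even number of districts. Pair these districts, and for each pair exchange along a path from $v$ to a vertex of $X_0$. Now all odd degrees occur in $X_0$. Fix a district $S^*$. For every $S\ne S^*$, pair the odd vertices of $L_S$ and exchange $S$ with $S^*$ along a path for each pair. Then $L_{S^*}$ has even degrees too.

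We need at most $k^2n$ such paths. By (R2), we can choose them greedily, avoiding all previously moved edges and, apart from prescribed ends, all vertices already on $\sqrt n$ of them. In the end, each $L_S$ differs from $R_S$ by at most $2\sqrt\eta\,n$ edges at each vertex.

\step{Step 4. Completing the slots.}
Fix $S$. By (R1) and Lemma~\ref{lem:h}(ii), orient $L_S$ with all in-degrees $2r$. Every out-degree is even and at most $4r$. Split each vertex into one \emph{head} holding its incoming edges and two \emph{middles}, each holding an even number, at most $2r$, of its outgoing edges. Add loops at the middles to obtain a $2r$-regular multigraph. By Petersen's theorem it has a decomposition into $r$ two-factors. Assign one to each group of $S$.

After its loops are deleted, a two-factor consists of cycles that alternate between heads and middles and cover all heads. Traversing these cycles partitions its edges into $|S|$ paths $vxw$ of $L_S$. Each vertex of $S$ occurs once as $v$, once as $w$ and at most twice as $x$. Add the spokes from $a$ to $v$ and from $w$ to $a'$. This produces $|S|$ paths of length $2\ell+2$ from $a$ to $a'$, called \emph{routes}. Each vertex is inner to at most four routes of the group. The routes of all groups partition the unused edges of $G$.

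Process the groups in turn. A member $P$ and a route are \emph{compatible} if no inner vertex of the route is already in $P$. These inner vertices lie in $Z_P$, where $P$ uses at most $2\gamma n$ vertices. So $P$ is incompatible with at most $8\gamma n\le|S|/2$ routes. Conversely, a vertex occurs in at most $2\gamma n$ copies as a core vertex, an offer or a non-terminal vertex of a slot. At most three inner vertices of a route are terminals, and these belong to other groups. So a route is incompatible with at most
\[
2(2\ell+1)\gamma n+3n/(10k)\le|S|/2
\]
members. Hall's theorem matches the members to compatible routes. Once every group is processed, all slots are filled and all edges are used. This proves Theorem~\ref{thm:main}.\qed

\section{Proof of Lemma~\ref{lem:bulk}}\label{sec:bulk}

Choose $\eps\ll1/D\ll\eps_1\ll\eps_2\ll\delta$. Implicit constants depend only on $\alpha,\beta,\ell,\delta$; those in $O_K(\cdot)$ may also depend on $K$. Call the $\delta m$ edges in (A3)(a), or the leaf edges in (A3)(b), \emph{flexible}. Call the other edges of $T'$ outside $T[C]$ \emph{rigid}. By (A1) and (A2), there are $(1-\delta\pm O(\eps))m$ rigid edges.

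A \emph{placement} of a piece $Q$ in copy $P$ is a map $\psi:V(Q)\to V\setminus F_P$ that, together with $\phi_P$, sends all edges incident with $Q$ to edges of $H$. It need not be injective. We shall choose a distribution on placements for every $(P,Q)$. The \emph{load} of an edge of $H$ is the expected number of tree edges mapped to it, over all copies. The load of a pair $(P,y)$ is the expected number of non-core vertices of $P$ mapped to $y$. Our first goal is to make every edge load exactly $1-\eta$.

\step{Step 1. Random walks.}
Let $c:E(H)\to[\delta/2,2]$, extended by zero to non-edges. For $x\in V$ put
\[
c_P(x)=\sum_{y\notin F_P}c(xy),\qquad W_P(x,y)=\mathbf 1_{y\notin F_P}\,c(xy)/c_P(x).
\]
On $V\setminus F_P$ this is a reversible Markov chain, with stationary distribution $\pi_P$ proportional to $c_P$. Its entries are $O(1/n)$. By (A1) and hypothesis (ii) of the theorem, $W_P^\ell(x,y)=\Omega(1/n)$ for all $x\in V$ and $y\notin F_P$. So every $\ell$ steps reduce the total variation distance from $\pi_P$ by a constant factor. One further step turns this into a pointwise bound:
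\begin{equation}\label{eq:mix}
W_P^j(x,y)=(1\pm\eps_1)\pi_P(y)\qquad\text{for }j\ge D.
\end{equation}

Choose a placement $\psi$ of $Q$ with probability proportional to
\[
\prod_{e\text{ incident with }Q}c(\psi(e))\Big/\prod_{u\in V(Q)}c_P(\psi(u))^{d(u)-1},
\]
where $d(u)$ counts the edges of the numerator at $u$. If $Q$ has one anchor, this is the tree-indexed $W_P$-walk from that anchor. If it has anchors $t,t'$, it is the walk from $\phi_P(t)$ reweighted by $c(v\phi_P(t'))/c_P(v)$, where $v$ is the image of the neighbour of $t'$ in $Q$. The same holds with $t$ and $t'$ exchanged. Condition on the walk up to a point at least $D$ steps before $v$. By \eqref{eq:mix}, the expectation of the reweighting factor is then constant up to a factor $1\pm\eps_1$.

Direct each edge $uu'$ incident with $Q$ away from a nearest anchor $t$, and let $j$ be the distance from $t$ to $u$. By (P2),
\begin{equation}\label{eq:law}
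\mathbb P\big(\psi(u)=x,\ \psi(u')=y\big)=(1\pm3\eps_1)W_P^j(\phi_P(t),x)W_P(x,y).
\end{equation}

\step{Step 2. The rigid edges.}
Temporarily remove the paths or leaves in (A3), and use Step~1 with $c\equiv1$. Nonzero entries of $W_P$ are then $(1\pm O(\eps))/(2m)$. For $t\in C$, put $\nu_j(x)=\sum_PW_P^j(\phi_P(t),x)$. By (C1), $\nu_0\equiv1$, and by (A1),
\[
\nu_{j+1}(y)=\frac{1\pm O(\eps)}{2m}\Big(\sum_{x\in N_H(y)}\nu_j(x)\pm\eps n\Big).
\]
Using this for $j<D$ and \eqref{eq:mix} afterwards, we get $\nu_j(x)=1\pm O(\eps_1)$ for every $j$. Hence \eqref{eq:law} gives the following.
\begin{enumerate}[label=\rm(B\arabic*)]
\item Each edge has load at most $1-\delta+O(\eps_1)$. The edge loads at each vertex sum to $2(1-\delta)m\pm O(\eps_1)n$.
\item Each pair has load at most $(1-\delta)/2+O(\eps_1)$.
\item In case (b), let $M(x)$ be the expected number of flexible leaves whose parent is at $x$, over all copies. Let $M(x,y)$ be the contribution from copies with $y\in F_P$. Then $M(x)=\delta m\pm O(\eps_1)n$, and $M(x,y)=O(\eps)n$ for $y\ne x$.
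\end{enumerate}
For the last bound, use (A3)(b) for parents in $C$. Any other parent is at $x$ with probability $O(1/n)$ in each copy, and at most $\eps n$ copies have $y\in F_P$.

We now modify the \emph{central} pieces, those with a big anchor. The edge from such a piece to its anchor is also called central, and its end in the piece is the \emph{first vertex}. Write $\sum_tk_t=\theta m$. If $\theta=0$, no modification is needed.

For each vertex $y$ and segment $J$, independently choose a big vertex $\tau(y,J)$, equal to $t$ with probability $p_t=k_t/(\theta m)$. By (P3), nonzero $p_t$ are at least $n^{-0.2}$. Consider a placement in a copy $P\in J$ of a piece anchored at $t$, with first vertex at $y$. Multiply its probability by $\mathbf 1_{\tau(y,J)=t}/p_t$. With high probability the total for each $(P,Q)$ is $1\pm o(1)$. Rescale it to $1$.

By (C2), this has the following consequence.
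\begin{enumerate}[label=\rm(B\arabic*),start=4]
\item For $x\in J$, only the copy $P=P(x,\tau(y,J))$ can send a central edge from $x$ to $y$. This is the only central edge by which $P$ can reach $y$. Its load $s(x,y)$ is $0$ or $(1\pm O(\eps))\theta/2$.
\end{enumerate}
We claim that (B1)--(B3) still hold with high probability. By (B4), the contributions of central edges to individual edge loads, and of first vertices to pair loads, obey the same upper bounds as before. Before rescaling, every other quantity in (B1)--(B3) has unchanged expectation, and its random part is a sum of independent terms indexed by $(y,J)$. In one copy, the placements with first vertex at $y$ have total weight $O(1)$. Each term is therefore $O_K(\sqrt n)$ for the sums at a vertex and for $M$. It is $O_K(n^{-1/2})$ for the remaining loads, since these require a further step to hit a specified vertex. Chernoff's inequality proves the claim. Fix such a choice of $\tau$, and let $b(e)$ be the resulting edge loads.

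\step{Step 3. The flexible edges.}
Let $f:E(H)\to\{0,\pm\eps_2\}$ have sum zero, and put $c=1-\eta+f-b$. By (B1) and (A2),
\[
\delta/2\le c(e)\le1+\eps_2,\qquad \sum_yc(xy)=2\delta m\pm O(\eps_2)n,\qquad\sum_ec(e)=\delta mn.
\]
We place the flexible edges so that they add $c(e)\pm O(\eps_1)$ to each edge load, and all pair loads remain at most $1-\delta/4$.

In case (a), use Step~1 with these weights $c$. Consider a flexible edge at distance at least $D$ from both its anchors. By \eqref{eq:mix} and \eqref{eq:law}, it is mapped to $xy$ with probability $(1\pm O(\eps_1))c(xy)/(\delta mn)$ in each copy with $x,y\notin F_P$. By (P2), there are only $O(D\eps)m$ other flexible edges. Each adds $O(1/n)$ to any edge load, summed over all copies; for an edge at an anchor this uses (C1). The added load is thus $c(xy)\pm O(\eps_1)$. Since $\pi_P(y)\le3/(2n)$, each pair load grows by at most $\delta$, as required.

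In case (b), start with weight $c(xy)/2$ in each direction of every edge. As $h(H)\ge\lambda n/2$, Lemma~\ref{lem:h}(i) and (B3) let us correct these weights to numbers $c^+(x,y)$ with
\[
c^+(x,y)+c^+(y,x)=c(xy),\qquad\sum_yc^+(x,y)=M(x),\qquad0\le c^+(x,y)\le\tfrac12+\tfrac{\delta}{10}.
\]
If a flexible leaf of $P$ has its parent at $x$, send it to $y\notin F_P$ with probability proportional to $c^+(x,y)$. This probability is $(1\pm O(\eps))c^+(x,y)/M(x)$. By (B3), the load added from $x$ to $y$ is $(1\pm O(\eps))c^+(x,y)$. Each pair load grows by at most $1/2+\delta/5$, so by (B2) it stays below $1-\delta/4$.

For each $f$ we have obtained distributions whose vector of edge loads $a_f$ satisfies $|a_f(e)-(1-\eta+f(e))|\le\eps_2/2$. We claim that the constant vector $1-\eta$ is in the convex hull of the $a_f$. Otherwise, there is $q\in\mathbb R^{E(H)}$ with $\langle q,a_f-(1-\eta)\rangle<0$ for every $f$. By (A2), all the vectors $a_f-(1-\eta)$ have sum zero, so we may translate $q$ to have median zero. There is then an admissible $f$ with $q(e)f(e)=\eps_2|q(e)|$ for all $e$. For this $f$,
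\[
\langle q,a_f-(1-\eta)\rangle\ge\tfrac12\eps_2\sum_e|q(e)|\ge0,
\]
a contradiction.

Take the corresponding mixture of distributions. Every edge now has load exactly $1-\eta$, every pair has load at most $1-\delta/4$, and (B4) still holds. By construction,
\begin{equation}\label{eq:density}
\text{a placement of $Q$ has probability $O_K(n^{-|Q|})$, or $O_K(n^{0.2-|Q|})$ if $Q$ is central.}
\end{equation}

\step{Step 4. Rounding.}
Form a hypergraph whose tasks are the pairs $(P,Q)$. Its resources are the edges of $H$, the pairs $(P,y)$, and a symbol $[x,y]$ whenever $s(x,y)>0$. Each injective placement gives a hyperedge, weighted by its probability, consisting of its task and the edges and pairs it uses. There is one exception: if its central edge goes from $x$ to $y$, it contains $[x,y]$ in place of both $xy$ and $(P,y)$.

We check that this is an $(n,2K+1,0.09)$-system. There are at most $n^2$ tasks. At most $n$ belong to one copy, and by (C1) at most $n$ have an anchor at a given host vertex. By \eqref{eq:density}, prescribing the images of $i$ vertices of a piece costs a factor $O_K(n^{0.2-i})$. Requiring a repeated image costs a further factor $O_K(1/n)$. So omitting non-injective placements changes each total by $O_K(n^{-0.8})$.

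A task and a resource prescribe at least one vertex. Two host edges prescribe at least three, or at least two if one of them meets an anchor. A pair $(P,y)$ and another resource fix the copy and prescribe at least two vertices, unless the other resource joins $y$ to an anchor. All these codegrees are $O_K(n^{-0.8})$. In the excepted situation the anchor is not big, since central edges were replaced by symbols. It therefore has at most $n^{0.9}$ pieces, none central, and the codegree is $O_K(n^{-0.1})$.

Independently for each edge $xy$ of $H$, make exactly one of $[x,y]$, $[y,x]$ and $xy$ alive. The first two have probabilities $s(x,y)/(1-\eta)$ and $s(y,x)/(1-\eta)$. By (B4), each pair $(P,y)$ is replaced by at most one symbol. Make the pair alive unless this symbol is alive. By (P3), (B1) and (B4), all these probabilities are bounded below by a positive constant. Each choice governs at most five resources.

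No hyperedge contains two resources governed by the same choice. Indeed, the choice for $(P,y)$ belongs to an edge from $y$ to the image of a big vertex of $P$, and the only edge of a placement that meets such an image is its central edge.

By Lemma~\ref{lem:thin}, the alive resources form an $(n,2K+1,0.02)$-system. Its edges and symbols have weight $1-\eta\pm o(1)$. The same upper bound holds for pairs: a pair of load $a\le1-\eta$, of which $s$ is central, gets weight
\[
\frac{a-s}{1-s/(1-\eta)}\pm o(1)\le1-\eta+o(1).
\]
Apply Lemma~\ref{lem:round} with $\eta/2$, transferring each value $g(xy)$ to the unique alive resource representing $xy$. The resulting matching selects an injective placement of every piece in every copy. By our choice of alive resources, no edge is used twice and no copy uses a vertex twice. The unused edges satisfy $g(L')\le2\eta g(E(H))+n^{0.02}$, which proves Lemma~\ref{lem:bulk}.\qed

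\end{document}
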